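\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Global sup-norms of cusp forms of large level in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Hecke--Maa{\ss} cusp form on $\GL(n)$ of level $N$, arbitrary character and bounded eigenvalue, and let $r_\phi$ be the residue at $1$ of its Rankin--Selberg $L$-function. For $n=3,4$ and square-free $N$ we prove $\|\phi\|_\infty\ll N^{-1/(8n+4)+\eps}r_\phi^{-1/2}$, where the supremum is over the whole space, cusps included. Above a fixed compact set of level one we obtain $|\phi|\ll N^{-1/1000}r_\phi^{-1/2}$ for every $n\geq3$ and every $N$.
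\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal H=\GL_n(\R)/\R^\times{\rm O}(n)$, let $\Gamma_0(N)\subseteq\GL_n(\Z)$ consist of the matrices with last row $(0,\ldots,0,\ast)$ modulo $N$, and put $X_0(N)=\Gamma_0(N)\backslash\mathcal H$. We fix an invariant measure on $\mathcal H$ and normalize a Hecke--Maa{\ss} cusp form $\phi$ of level $N$ by
\begin{equation}\label{norm}
 \int_{X_0(N)}|\phi(z)|^2\,dz=1.
\end{equation}
The volume of $X_0(N)$ is $N^{n-1+o(1)}$, so $|\phi|$ is about $N^{(1-n)/2}$ in mean square. Suppose that the Laplace eigenvalue is bounded and that $z$ lies above a fixed compact subset of $X_0(1)$. Then the differential equation gives $\phi(z)\ll1$ and no more. The sup-norm problem in the level aspect asks for a bound $N^{-\delta}$ with $\delta>0$, ideally on all of $X_0(N)$.

For $n=2$ and square-free $N$ this was achieved by Blomer and Holowinsky \cite{BH}, with $\delta=1/37$. The exponent was raised to $1/6-\eps$ by Harcos and Templier \cite{HT} and, for trivial character, to $1/4-\eps$ by Khayutin, Nelson and Steiner \cite{KNS}. General levels are treated by Saha \cite{Sa}. All these bounds hold on the entire surface.

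In higher rank most work concerns the eigenvalue aspect. There one has power savings on compact sets \cite{BM,HRR,Ma}, see also \cite{BHMM}. The cusps are a separate matter: Brumley and Templier \cite{BT} found very large values there, and global upper bounds are given in \cite{BHM1,BHM2,FT}. In the level aspect, Hu \cite{Hu} treated special vectors of prime power level and Toma \cite{To1} treated division algebras. The closest predecessor of this article is Toma's work \cite{To2} on $\Gamma_0(N)$. He obtains a power saving above compact subsets of $X_0(1)$ when $N$ is prime. His result is unconditional if $n$ is prime, and otherwise rests on a consequence of the Riemann hypothesis. The exponents decay like a power of $n$.

We know of no global bound $\|\phi\|_\infty\ll N^{-\delta}$ for any $n\geq3$. The difficulty is visible already for $n=3$. There are points at which cusp forms are not yet forced to decay, and which about $N$ elements of $\Gamma_0(N)$ move by a bounded distance. At such points the pre-trace inequality gives only $\phi(z)\ll N^{1/2}$.

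Our main purpose is to prove a global power saving on $\GL(3)$ and $\GL(4)$. Let $\pi$ be the representation generated by $\phi$, and put
\begin{displaymath}
 r_\phi:=\underset{s=1}{\rm res}\,L(s,\pi\times\tilde\pi).
\end{displaymath}
Throughout, implied constants may depend on $n$, on $\eps$, and on a fixed upper bound for the Laplace eigenvalue.

\begin{theorem}
Let $n\in\{3,4\}$, let $N$ be square-free, and let $\phi$ be a Hecke--Maa{\ss} cusp form on $\GL(n)$ of level $N$ and character $\chi$, normalized by \eqref{norm}. Then
\begin{displaymath}
 \|\phi\|_\infty\ll N^{\eps}\Bigl((Nr_\phi^2)^{-\frac1{8n+4}}+(Nr_\phi^2)^{-\frac14}\Bigr).
\end{displaymath}
In particular,
\begin{displaymath}
 \|\phi\|_\infty\ll N^{-\frac1{28}+\eps}r_\phi^{-1/2}\quad(n=3),\qquad
 \|\phi\|_\infty\ll N^{-\frac1{36}+\eps}r_\phi^{-1/2}\quad(n=4).
\end{displaymath}
\end{theorem}

The factor $r_\phi^{-1/2}$ compares the $L^2$-normalization with the arithmetic one: the first Fourier coefficient of a newform has size $N^{(1-n)/2+o(1)}r_\phi^{-1/2}$. One expects $r_\phi=N^{o(1)}$. The upper bound is a theorem of Li \cite{Li}. For $n=2$ the lower bound is due to Hoffstein and Lockhart \cite{HL}, and it is an input to \cite{BH}. For $n\geq3$ only polynomial lower bounds are known in general \cite{Br}, and we have not been able to remove this factor. Theorem 1 is an unconditional inequality, and it saves a power of $N$ as soon as $r_\phi\geq N^{-\eta}$ for some fixed $\eta<1/2$. Few forms can violate this condition.

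\begin{cor}
Let $n$, $N$ and $\chi$ be as in Theorem 1, and fix $0<\eta<1/2$. All but $O(N^{n-1-\eta+\eps})$ of the newforms of level $N$, character $\chi$ and bounded eigenvalue satisfy
\begin{displaymath}
 \|\phi\|_p\ll N^{-\frac{1-2\eta}{8n+4}\left(1-\frac2p\right)+\eps}\qquad(2\leq p\leq\infty).
\end{displaymath}
In particular, all but $O(N^{n-1-1/80})$ of them satisfy $\|\phi\|_\infty\ll N^{-1/37}$.
\end{cor}

For $n\geq5$ our estimate in the cusps is too weak, and we make no global claim. Away from the cusps the method works in every rank. It then needs no assumption on the level, and the exponent can be taken independent of $n$.

\begin{theorem}
Let $n\geq3$ and $N\geq1$ be arbitrary, and let $\phi$ be a Hecke--Maa{\ss} cusp form on $\GL(n)$ of level $N$ and character $\chi$, normalized by \eqref{norm}. Let $\Omega\subseteq X_0(1)$ be compact. If $z$ lies above $\Omega$, then
\begin{displaymath}
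 \phi(z)\ll_\Omega N^{-\frac1{1000}}r_\phi^{-1/2}.
\end{displaymath}
If ${\rm diag}(1,\ldots,1,N)^{-1}z$ also lies above $\Omega$, then $\phi(z)\ll_\Omega N^{-1/1000}$.
\end{theorem}

Because of the factor $r_\phi^{-1/2}$, this does not contain the unconditional result of \cite{To2} for prime $n$ and $N$.

Here is an outline of the proofs. Following \cite{BH}, we divide the space into major and minor arcs. A point $z$ is a pair of lattices $\Lambda\subseteq\Lambda'$ with quotient $\Z/N\Z$. The role of the denominator of a rational approximation is played by a single number $h(z)\ll N^{1/n}$, the product of the minima of $\Lambda$ and of the dual of $\Lambda'$.

If $h(z)$ is small, then one of two Epstein zeta functions is large near $z$, and the Rankin--Selberg integral shows that $\phi$ has little mass there. This replaces the Fourier expansion and requires no pointwise bounds for ramified Whittaker functions. For $n\leq4$ the geometric mean of the two resulting bounds is just strong enough to offset the large stabilizers in the cusps.

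If $h(z)$ is large, we use the amplification method of Iwaniec and Sarnak \cite{IS}. Short amplifiers produce only commuting matrices, which suffices for Theorem 1. The idea of confining such matrices to a subalgebra appears in \cite{SV,To1,To2}. For Theorem 2 the amplifier is much too long for this. There we show instead that the matrices take few values on $\Lambda'/\Lambda$, and that each value is taken rarely.

Sections 2 and 3 collect the facts about lattices and Rankin--Selberg integrals that we need. The major arcs are treated in Section 4 and the minor arcs in Sections 5 and 6. Section 7 deduces Theorem 1 and Corollary 1, and Sections 8 and 9 prove Theorem 2. The letter $\eps$ denotes an arbitrarily small positive number, not always the same.

\section{Cusp forms and lattices}

Write $G=\GL_n$, and let $K_0(N)\subseteq G(\hat\Z)$ be defined by the same congruence as $\Gamma_0(N)$. A Hecke--Maa{\ss} cusp form of level $N$ and character $\chi$ is a vector $\phi$ in a unitary cuspidal representation $\pi$ of $G(\A)$ that is invariant under $\R^\times{\rm O}(n)$ and satisfies $\phi(gk)=\chi(k_{nn})\phi(g)$ for $k\in K_0(N)$. It need not be a newform. We may assume that $N$ is large, since for bounded $N$ only a finite-dimensional space of cusp forms is involved. We write $\|\cdot\|$ for the operator norm on Euclidean $\R^n$, and $C$ for a sufficiently large constant.

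We use the following standard facts, see \cite{Ca}. A lattice $\cL\subseteq\R^n$ with successive minima $\lambda_1\leq\ldots\leq\lambda_n$ has a \emph{reduced} basis $b_i$, meaning that $|\sum y_ib_i|\asymp\sum|y_i|\lambda_i$ for real $y_i$. The minima of the dual lattice are $\lambda_j(\cL^\ast)\asymp1/\lambda_{n+1-j}$. By Minkowski's theorem,
\begin{displaymath}
 \varrho(\cL):=\lambda_1^n/\covol(\cL)\ll1.
\end{displaymath}
If $E$ and $F$ are subspaces of dimension $r$ spanned by vectors of $\cL$ and of $\cL^\ast$ respectively, then
\begin{equation}\label{sub}
 \covol(E\cap\cL)\gg\lambda_1^r,\qquad
 \covol(F\cap\cL^\ast)=\frac{\covol(F^\perp\cap\cL)}{\covol(\cL)}\gg\varrho(\cL)\lambda_1^{-r}.
\end{equation}

Let $z\in\mathcal H$ be represented by $g\in G(\R)$. We put
\begin{displaymath}
 \Lambda'=g^{-1}\Z^n,\qquad\Lambda=g^{-1}(\Z^{n-1}\times N\Z),\qquad\Xi=(\Lambda')^\ast .
\end{displaymath}
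Then $N\Lambda^\ast\subseteq\Xi\subseteq\Lambda^\ast$ and $\covol(\Lambda)\covol(\Xi)=N$. Let $l_1\leq\ldots\leq l_n$ be the minima of $\Lambda$ and $m_1\leq\ldots\leq m_n$ those of $\Xi$. We define
\begin{equation}\label{hk}
 h=h(z):=l_1m_1,\qquad\kappa:=\frac N{h^n}=\frac1{\varrho(\Lambda)\varrho(\Xi)}\gg1.
\end{equation}
Let $R=\End(\Lambda)\cap\End(\Lambda')$, so that $R^\times=g^{-1}\Gamma_0(N)g$. The action on $\Lambda'/\Lambda$ is a ring homomorphism
\begin{displaymath}
 a:R\to\Z/N\Z\qquad\text{with kernel}\qquad I=\Hom(\Lambda',\Lambda)=\Lambda\otimes\Xi.
\end{displaymath}
Finally let $\nu(z)=\#\{x\in R:\|x\|\leq C\}$.

\begin{lemma}
{\rm (a)} Every non-zero $x\in I$ satisfies $\|x\|\gg h$.

{\rm (b)} If $N$ is square-free, then $\nu(z)\ll\prod_{i,j}\max(1,(l_im_j)^{-1})$.

{\rm (c)} If $z$ lies above a compact set $\Omega\subseteq X_0(1)$, then every non-zero $x\in R$ satisfies $\|x\|\gg_\Omega1$. Moreover $\nu(z)\ll_\Omega1$ and $\varrho(\Lambda)\asymp_\Omega1/\kappa$.
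\end{lemma}

\textbf{Proof.} If $b_i$ and $\xi_j$ are reduced bases of $\Lambda$ and $\Xi$, then the $b_i\otimes\xi_j$ form a basis of $I$, and
\begin{equation}\label{tensor}
 \Bigl\|\sum y_{ij}\,b_i\otimes\xi_j\Bigr\|\asymp\sum|y_{ij}|\,l_im_j .
\end{equation}
This gives (a). For (b) we cover the ball of radius $C$ by $O(1)$ sets of diameter less than $1$ and take differences. So it suffices to count the $x\in R$ with $\|x\|<1$. The product of the non-zero eigenvalues of such an $x$ is a non-zero integer, so there are none, and $x$ is nilpotent. As $N$ is square-free, $a(x)=0$, and (b) follows from \eqref{tensor}. In (c) all minima of $\Lambda'$ are comparable, and so are those of $\Xi$. The claims follow from $R\subseteq\End(\Lambda')$ and \eqref{hk}.\\

\begin{lemma}
Let $B\subseteq\mathcal H$ be the unit ball about $z$, and $\bar B$ its image in $X_0(N)$. On the concentric ball of radius $1/2$, the function $\phi$ and its derivatives of any fixed order are
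\begin{displaymath}
 \ll\Bigl(\nu(z)\int_{\bar B}|\phi(w)|^2\,dw\Bigr)^{1/2}\leq\nu(z)^{1/2}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} Since the eigenvalue is bounded, elliptic regularity bounds these quantities by the $L^2$-norm of $\phi$ on $B$. The map $B\to\bar B$ has fibres of size at most $\nu(z)$.\\

\begin{lemma}
Let $N$ be square-free. If $l_km_{n-k}\leq N^{-\eps}$ for some $1\leq k<n$, then $\phi(z)\ll N^{-1}$.
\end{lemma}

\textbf{Proof.} Choose $k$ such that $\omega=l_km_{n-k}$ is minimal. For $i\leq k$ and $j\leq n-k$ the integer $\langle b_i,\xi_j\rangle$ is $O(\omega)$, hence zero. Let $W$ be the span of $b_1,\ldots,b_k$. The corresponding $b_i\otimes\xi_j$ lie in $I$, have norm $O(\omega)$, and generate a full lattice in $\Hom(\R^n/W,W)$. The function $u\mapsto\phi(g(1+u))$ on this space is periodic under that lattice. Its mean is a constant term of $\phi$, so it vanishes. A periodic function of mean zero is bounded by $O(\omega)$ times its largest first derivative, and the derivatives again have mean zero. By Lemma 2,
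\begin{displaymath}
 \phi(z)\ll_A\omega^A\nu(z)^{1/2}\qquad\text{for every }A.
\end{displaymath}
From $N\Lambda^\ast\subseteq\Xi\subseteq\Lambda^\ast$ we get $1/l_{i+1}\ll m_{n-i}\ll N/l_{i+1}$. Hence $l_i/l_{i+1}\gg\omega/N$ for all $i$, and $h\gg l_1/l_n\gg(\omega/N)^{n-1}$. Lemma 1(b) gives $\nu(z)\ll(N/\omega)^{n^3}$, and it remains to take $A$ large.

\section{The Rankin--Selberg integral}

We need two results on $L$-functions. The first is the bound towards the Ramanujan conjecture of \cite{LRS,MS}. With $\theta=\frac12-\frac1{n^2+1}$, the archimedean parameters of $\pi$ satisfy $|\Re\mu_i|\leq\theta$. At every prime $p$, ramified or not, the inverse roots of the Euler factors of $L(s,\pi)$ and of $L(s,\pi\times\tilde\pi)$ are at most $p^\theta$ and $p^{2\theta}$ in absolute value. So for real $s\geq1$, removing the Euler factors at $p\mid N$ from $L(s,\pi\times\tilde\pi)$ changes it by a factor $N^{o(1)}$. We call the remaining product $L^{(N)}(s)$. The second result is Li's theorem \cite[Theorem 2]{Li}, which gives
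\begin{equation}\label{li}
 L(1+\eps,\pi\times\tilde\pi)\ll N^\eps,\qquad r_\phi\ll N^\eps .
\end{equation}

For $s>1$ let
\begin{displaymath}
 E(z,s)=\sum_{0\neq\xi\in\Xi}\Bigl(\frac{|\xi|^n}{\covol(\Xi)}\Bigr)^{-s}.
\end{displaymath}
This is the Epstein zeta function of level one. It has a simple pole at $s=1$ with constant positive residue. The Whittaker function of $\phi$ factors as $W_\infty\cdot W_N\cdot\prod_{p\nmid N}W_p$, where $W_N$ is a function on $\prod_{p\mid N}G(\Q_p)$ and the $W_p$ are spherical with $W_p(1)=1$. Unfolding \cite{JS} gives
\begin{equation}\label{rs}
 \int_{X_0(N)}|\phi(z)|^2E(z,s)\,dz=c_n\,[G(\hat\Z):K_0(N)]\,L^{(N)}(s)\,Z_\infty(s)Z_N(s)\prod_{p\mid N}(1-p^{-ns})^{-1}
\end{equation}
with a constant $c_n>0$. Here, for $S\in\{\infty,N\}$,
\begin{displaymath}
 Z_S(s)=\int_{K_S}\int_{U_{n-1}\backslash\GL_{n-1}}|W_S({\rm diag}(y,1)k)|^2\,|\det y|^{s-1}\,dy\,dk .
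\end{displaymath}
The groups are taken over $\R$ or over $\prod_{p\mid N}\Q_p$, $U_{n-1}$ is the upper unipotent group, $K_S$ is the standard maximal compact subgroup, and maximal compact subgroups have volume one. These integrals converge for $s\geq1$.

\begin{lemma}
For fixed $0<\eps<1$ we have
\begin{displaymath}
 \int_{X_0(N)}|\phi(z)|^2E(z,1+\eps)\,dz\ll N^{2n^2\eps}r_\phi^{-1}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} By \eqref{norm}, the residue of \eqref{rs} at $s=1$ is a positive constant. Dividing \eqref{rs} by its residue and using \eqref{li}, we see that the integral in the lemma is
\begin{displaymath}
 \ll\frac{N^{2\eps}}{r_\phi}\cdot\frac{Z_\infty(1+\eps)}{Z_\infty(1)}\cdot\frac{Z_N(1+\eps)}{Z_N(1)} .
\end{displaymath}
By Stade's formula \cite{St}, $Z_\infty(s)$ is a constant multiple of $\Gamma_\R(ns)^{-1}\prod_{i,j}\Gamma_\R(s+\mu_i+\bar\mu_j)$. The $\mu_i$ are bounded and $|\Re\mu_i|\leq\theta$, so the archimedean quotient is $O(1)$.

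For $k\in K_N$ the function $W_N(\,\cdot\,k)$ is right invariant under the principal congruence subgroup of level $N$. It therefore vanishes at ${\rm diag}(t_1,\ldots,t_n)$ unless $|Nt_i/t_{i+1}|_p\leq1$ for all $i$ and all $p\mid N$. By the Iwasawa decomposition, the integrand of $Z_N(s)$ is supported on $|\det y|\leq N^{n^2}$. So the last quotient is at most $N^{n^2\eps}$.

\section{The major arcs}

\begin{lemma}
For all $n$, $N$ and $z$ we have
\begin{displaymath}
 |\phi(z)|^2\ll N^\eps r_\phi^{-1}\,\nu(z)\min\bigl(\varrho(\Lambda),\varrho(\Xi)\bigr).
\end{displaymath}
\end{lemma}

\textbf{Proof.} Keeping one term of the series, we have $E(w,1+\eps)\gg\varrho(\Xi)^{-1}$ for $w$ in the unit ball about $z$. Lemmas 2 and 4 give the bound with $\varrho(\Xi)$.

For the other bound consider $\phi^\vee(g)=\phi(g^{-\top}d)$, where $d={\rm diag}(1,\ldots,1,N^{-1})$ is embedded at the finite places. Since $d^{-1}K_0(N)^{-\top}d=K_0(N)$, this is a cusp form in $\tilde\pi$ of level $N$ and character $\bar\chi$. It has the same norm, eigenvalue and residue as $\phi$. In terms of lattices, $|\phi|$ at the pair $\Lambda\subseteq\Lambda'$ equals $|\phi^\vee|$ at the dual pair $\Xi\subseteq\Lambda^\ast$. Passing to the dual pair interchanges $\Lambda$ and $\Xi$ and transposes $R$. So the first bound, applied to $\phi^\vee$, gives the bound with $\varrho(\Lambda)$.\\

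The next lemma is the only place where we use $n\leq4$.

\begin{lemma}
If $n\in\{3,4\}$ and $N$ is square-free, then for every $z$
\begin{displaymath}
 |\phi(z)|^2\ll N^\eps\,\frac{(1+h)^{n/2}}{N^{1/2}r_\phi}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} By Lemma 3 and \eqref{li} we may assume $l_im_j\geq N^{-\eps}$ whenever $i+j\geq n$. For $n=3$, Lemma 1(b) then gives $\nu(z)\ll N^\eps\max(1,h^{-1})$. For $n=4$ the pairs $(i,j)=(1,2)$ and $(2,1)$ also contribute. Both $l_1m_2$ and $l_2m_1$ are at least $h$, and their product is $h\,l_2m_2\geq hN^{-\eps}$. So together they contribute at most $N^\eps\max(1,h^{-1})$, and $\nu(z)\ll N^\eps\max(1,h^{-2})$. In both cases
\begin{displaymath}
 \nu(z)h^{n/2}\ll N^\eps(1+h)^{n/2}.
\end{displaymath}
By \eqref{hk} the minimum in Lemma 5 is at most $h^{n/2}N^{-1/2}$, and the lemma follows.

\section{Amplification}

Let $R_{(N)}$ be the set of all $x/d$ with $x\in R$ and $(d,N)=1$. The homomorphism $a$ extends to this ring. We define the \emph{degree} of $x\in R_{(N)}$ by
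\begin{displaymath}
 \deg x:=[\Lambda+x\Lambda:\Lambda].
\end{displaymath}
It is the product of the denominators of the elementary divisors of $x$. Thus it is coprime to $N$, it is unchanged by transposition, and it is a common denominator for the minors of $x$ of all sizes. Moreover $(\deg x)x\in R$ and $\deg(x\pm y)\leq\deg x\deg y$.

Let $(\log N)^2\leq L\leq N$, and let $\cP$ be the set of primes $p\in[L,2L]$ with $p\nmid N$, so that $\#\cP\gg L/\log L$. Among the $\gamma\in R_{(N)}^\times$ with $\|\gamma\|,\|\gamma^{-1}\|\leq C$, let
\begin{itemize}
\item $\cN_1$ count those with $\deg\gamma=q$ and $\deg\gamma^{-1}=p$,
\item $\cN_2$ count those with $\deg\gamma=\deg\gamma^{-1}=pq$,
\item $\cN_3$ count those with $\deg\gamma=\deg\gamma^{-1}=p^2$ and $p\gamma\in R$,
\end{itemize}
for some $p,q\in\cP$, not necessarily distinct. Note that $\cN_3\leq\cN_2$ and that $|\det\gamma|=\deg\gamma^{-1}/\deg\gamma$.

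\begin{lemma}
We have
\begin{displaymath}
 |\phi(z)|^2\ll N^\eps\Bigl(\frac{\nu(z)}L+\frac{\cN_1}{L^{n+1}}+\frac{\cN_2}{L^{2n}}+\frac{\cN_3}{L^{2n-2}}\Bigr).
\end{displaymath}
\end{lemma}

\textbf{Proof.} The amplifier is of the kind used in \cite{HRR}. For $p\in\cP$ let $K_p=G(\Z_p)$ and
\begin{displaymath}
 \tau_p=p^{(1-n)/2}\,\mathbf 1_{K_p{\rm diag}(p,1,\ldots,1)K_p},\qquad
 \sigma_p=p^{1-n}\,\mathbf 1_{K_p{\rm diag}(p,1,\ldots,1,p^{-1})K_p}.
\end{displaymath}
Two distinct lattices have at most one common sublattice of index $p$. Hence $\tau_p\ast\tau_p^\ast=c_p\mathbf 1_{K_p}+\sigma_p$ with $1<c_p<2$, where $f^\ast(x)=\overline{f(x^{-1})}$. If $\tau_p$ acts on $\phi$ by $\lambda$, then $\sigma_p$ acts by $|\lambda|^2-c_p$, so one of the two eigenvalues has absolute value at least $1/2$. We can therefore choose
\begin{displaymath}
 A=\sum_{p\in\cP}x_p\tau_p\qquad\text{or}\qquad A=\sum_{p\in\cP}x_p\sigma_p
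\end{displaymath}
with $|x_p|\leq1$ such that the eigenvalue of $A$ on $\phi$ is $\gg L/\log L$.

Let $f=f_\infty\otimes f_N\otimes A$. Here $f_N$ is $\bar\chi(k_{nn})$ on the component of $K_0(N)$ at $N$ and zero elsewhere. The function $f_\infty$ is a fixed bi-${\rm O}(n)$-invariant bump on $G(\R)/\R_{>0}$, so narrow that its eigenvalue is $\gg1$ on all forms under consideration. Give $K_0(N)$ volume one, in accordance with \eqref{norm}. Then $(\pi(f)\phi)(g)$ is the integral of $\phi(y)$ against $\sum_{\gamma\in G(\Q)}f(g^{-1}\gamma y)$, and Cauchy--Schwarz gives
\begin{equation}\label{pre}
 |(\pi(f)\phi)(g)|^2\ll\sum_{\gamma\in G(\Q)}|(f\ast f^\ast)(g^{-1}\gamma g)| .
\end{equation}
We now write $\gamma$ for $g^{-1}\gamma g$. Only $\gamma\in R_{(N)}^\times$ with $|\det\gamma|\asymp1$ and $\|\gamma^{\pm1}\|\leq C$ contribute, and it remains to bound $A\ast A^\ast$.

The terms $\tau_p\ast\tau_q^\ast$ contribute $O(L\nu(z)+L^{1-n}\cN_1)$. The terms $\sigma_p\ast\sigma_q$ with $p\neq q$ contribute $O(L^{2-2n}\cN_2)$. For the remaining terms, call two lattices adjacent if their intersection has index $p$ in both. Then $(\sigma_p\ast\sigma_p)(\gamma)$ is $p^{2-2n}$ times the number of lattices $M$ adjacent to both $\Lambda$ and $\Lambda_2=\gamma\Lambda$. This vanishes unless $\deg\gamma=\deg\gamma^{-1}\in\{1,p,p^2\}$.

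If $\deg\gamma=1$, there are $O(p^{2n-2})$ such $M$.

If $\deg\gamma=p$, then either $M\subseteq\Lambda+\Lambda_2$, or $M\cap\Lambda_2\subseteq(\Lambda+M)\cap(\Lambda+\Lambda_2)=\Lambda$. In the second case $M\cap\Lambda_2=\Lambda\cap\Lambda_2$. Each alternative leaves $O(p^{n-1})$ choices.

If $\deg\gamma=p^2$, then $M\subseteq\Lambda+\Lambda_2$, because $[\Lambda+M+\Lambda_2:\Lambda]\leq p^2$. It follows that $M=(\Lambda+M)\cap(\Lambda_2+M)$. So $M$ is determined by two subgroups of order $p$, one in $(\Lambda+\Lambda_2)/\Lambda$ and one in $(\Lambda+\Lambda_2)/\Lambda_2$. There are at most $(p+1)^2$ choices. If both quotients are cyclic there is at most one, and otherwise $p\gamma\in R$ or $p\gamma^{-1}\in R$.

Altogether the right side of \eqref{pre} is $\ll L\nu(z)+L^{1-n}\cN_1+L^{2-2n}\cN_2+L^{4-2n}\cN_3$. The left side is $\gg N^{-\eps}L^2|\phi(z)|^2$.

\section{Commuting matrices}

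Let $\cB(X)=\{x\in R:\|x\|\leq2CX\}$, and let $\cB_0(X)$ be the set of its nilpotent elements. Commutators lie in $I$, because $\Z/N\Z$ is commutative. By Lemma 1(a) there is a constant $0<c<1$ such that, for $X\geq1$ and
\begin{equation}\label{small}
 X^2\leq ch,
\end{equation}
the elements of $\cB(X)$ commute and $\cB(X)\cap I=\{0\}$.

\begin{lemma}
If \eqref{small} holds for $X=2L$, then
\begin{displaymath}
 \cN_1\ll L^2\,\#\cB_0(2L),\qquad\cN_3\ll L\,\#\cB_0(2L).
\end{displaymath}
If it holds for $X=4L^2$, then $\cN_2\ll L^2\,\#\cB_0(4L^2)$.
\end{lemma}

\textbf{Proof.} Let $\mathcal A$ be the commutative $\Q$-algebra generated by $\cB(X)$. Its quotient by the nilradical is a product of number fields of total degree at most $n$. Fix $p$ and $q$, and put $d=q$, $pq$, $p$ for $\cN_1$, $\cN_2$, $\cN_3$ respectively. Each $\gamma$ to be counted has $d\gamma\in\cB(X)$, so it lies in $\mathcal A$.

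Consider the image $\bar\gamma$ of $\gamma$ in one of the number fields. Both $(pq)^2\bar\gamma$ and $(pq)^2\bar\gamma^{-1}$ are algebraic integers, so the ideal $(\bar\gamma)$ has $O(1)$ possibilities. The conjugates of $\bar\gamma$ are eigenvalues of $\gamma$, so they have size $\asymp1$. Two such numbers that generate the same ideal differ by a unit with bounded conjugates. There are $O(1)$ such units of degree at most $n$.

Hence the image of $\gamma$ modulo the nilradical takes $O(1)$ values. If $\gamma$ and $\gamma'$ have the same image, then $d(\gamma-\gamma')\in\cB_0(X)$. Summing over the primes completes the proof.

\section{Proof of Theorem 1}

Let $N$ be square-free and $n\geq3$. We claim that
\begin{equation}\label{minor}
 |\phi(z)|^2\ll N^\eps h^{-1/4}\qquad\text{if }h\geq1.
\end{equation}
By Lemma 1(b) we have $\nu(z)\ll1$. Define $L$ by $16L^4=ch$. If $L<(\log N)^2$, then \eqref{minor} follows from Lemma 2. Otherwise Lemmas 7 and 8 apply. Nilpotent elements of $R$ lie in $I$, so $\cB_0(4L^2)=\{0\}$, and $\cN_1,\cN_2,\cN_3\ll L^2$. Thus $|\phi(z)|^2\ll N^\eps/L$, as claimed.

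Now let $n\in\{3,4\}$ and $Q=N^{1/2}r_\phi$. We use \eqref{minor} if $h\geq\max(1,Q^{4/(2n+1)})$, and Lemma 6 otherwise. For every $z$ this gives
\begin{displaymath}
 |\phi(z)|^2\ll N^\eps\bigl(Q^{-1/(2n+1)}+Q^{-1}\bigr),
\end{displaymath}
which is the first assertion of Theorem 1. The second follows from it and \eqref{li}.\\

\textbf{Proof of Corollary 1.} By Theorem 1 and interpolation with \eqref{norm}, it suffices to show
\begin{equation}\label{avg}
 \sum_\phi r_\phi^{-1}\ll N^{n-1+\eps},
\end{equation}
where the sum is over the newforms in question. The last assertion of the corollary is then the case $\eta=1/75$.

Normalize $W_N(1)=1$. For $p\mid N$ the new vector on the diagonal torus is given by Shintani's formula in the inverse roots $\alpha_i$ of $L(s,\pi_p)$, see \cite{Mi}. The inner integral in $Z_N(1)$ does not depend on $k$, see \cite{Be}. By Cauchy's identity,
\begin{displaymath}
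 Z_N(1)=\prod_{p\mid N}\prod_{i,j}(1-\alpha_i\bar\alpha_j/p)^{-1}=N^{o(1)}.
\end{displaymath}
Taking residues in \eqref{rs}, we obtain $Z_\infty(1)=N^{1-n+o(1)}r_\phi^{-1}$.

The function $W_\infty$ is a multiple of the normalized Jacquet--Whittaker function, which is continuous in $\mu$ and never identically zero. Since $\mu$ stays in a compact set, Stade's formula gives $Z_\infty(1)\ll\int_{\mathcal C}|W_\infty(g)|^2dg$ for a fixed compact set $\mathcal C\subseteq G(\R)$. Also $|W_\infty(g)|^2\leq\int_{U_n(\Z)\backslash U_n(\R)}|\phi(ug)|^2du$. Finally, by Bessel's inequality we may sum the left side of \eqref{pre} over an orthonormal family. With $A=1$ and Lemma 1(c) this gives $\sum_\phi|\phi(ug)|^2\ll1$ for $g\in\mathcal C$. Hence $\sum_\phi Z_\infty(1)\ll1$, which is \eqref{avg}.

\section{Counting matrices of small degree}

From now on $N$ and $n\geq3$ are arbitrary, $z$ lies above $\Omega$, and implied constants may depend on $\Omega$. In this section we assume
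\begin{equation}\label{par}
 \delta=\tfrac1{900},\qquad\kappa\leq N^{2\delta},\qquad L=N^{4\delta},\qquad X\in\{2L,4L^2\}.
\end{equation}
In particular $h\geq1$ and $X\leq h^n$. Since $h\ll N^{1/n}$, condition \eqref{small} fails when $n$ is large. What survives is that short elements of $I$ have small rank.

For $x\in R_{(N)}$ let $H(x)$ be $\deg x$ times the product of the non-zero singular values of $x$.

\begin{lemma}
Let $x\in R_{(N)}$ have rank $r\geq1$.

{\rm (a)} We have $H(x)\gg1/\kappa$.

{\rm (b)} If $a(x)=0$, then $H(x)\gg h^r$.

{\rm (c)} The residues $a(x')$, where $x'\in R_{(N)}$ has the same image as $x$, lie in a subgroup of $\Z/N\Z$ of order $O(\kappa H(x)h^r)$. The same holds with kernel in place of image.
\end{lemma}

\textbf{Proof.} Let $E$ and $F$ be the images of $x$ and $x^\top$. The map $(\deg x)\wedge^rx$ has norm $H(x)$ and sends $\wedge^r\Lambda$ into itself. It is therefore a non-zero integer multiple of the tensor product of generators of $\wedge^r(E\cap\Lambda)$ and $\wedge^r(F\cap\Lambda^\ast)$. By \eqref{sub},
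\begin{equation}\label{H}
 H(x)\geq\covol(E\cap\Lambda)\covol(F\cap\Lambda^\ast)\gg\covol(E\cap\Lambda)\,\varrho(\Lambda)l_1^{-r}\gg\varrho(\Lambda).
\end{equation}
This proves (a). If $a(x)=0$, the same map sends $\wedge^r\Lambda'$ into $\wedge^r\Lambda$. We may then replace $\Lambda^\ast$ by $\Xi$ in the first inequality, and \eqref{sub} gives (b).

If $x'$ has image $E$, then $a(x')$ lies in the subgroup of $\Z/N\Z$ of order $[E\cap\Lambda':E\cap\Lambda]$. By \eqref{H} and \eqref{sub} this index is
\begin{displaymath}
 \frac{\covol(E\cap\Lambda)}{\covol(E\cap\Lambda')}\ll\frac{H(x)\,l_1^r}{\varrho(\Lambda)}\cdot\frac{m_1^r}{\varrho(\Xi)}=\kappa H(x)h^r .
\end{displaymath}
For kernels we apply this to $x^\top$ and the dual pair $\Xi\subseteq\Lambda^\ast$, which changes none of $a$, $H$, $h$ and $\kappa$.\\

Let $\cG(X)=\{\gamma\in R_{(N)}:\|\gamma\|\leq C,\ \deg\gamma\leq X\}$. We bound the image and the fibres of $a$ on this set separately. For the image we show that a sum of dilates is almost direct, so that a large image would not fit into $\Z/N\Z$.

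\begin{lemma}
The set $\fA=a(\cG(X))$ has $O(N^{1/4+178\delta})$ elements.
\end{lemma}

\textbf{Proof.} Let $t=\lceil N^{1/(6n)}\rceil$, so that $N^{(1/2-2\delta)/n}t^3\ll h\ll t^6$. Let $1\leq j\leq3$, and let $d_0,\ldots,d_j$ be differences of elements of $\cG(X)$. Suppose that
\begin{displaymath}
 x=d_0+td_1+\ldots+t^jd_j\qquad\text{satisfies}\qquad a(x)=0.
\end{displaymath}
We claim that $a(d_j)$ has additive order $O(N^{237\delta})$. We may assume $d_j\neq0$.

Let $s$ be the rank of $x$. We have $\deg x\leq X^8\ll N^{64\delta}$ and $\|x\|\ll t^3$. Lemma 9(b) gives $(h/t^3)^s\ll N^{64\delta}$, and hence
\begin{displaymath}
 h^s\ll N^{s/n}\ll N^{129\delta}.
\end{displaymath}
This is also true if $s=0$. Let $r$ be the rank of $d_j$, and $r'=\max(r-s,0)$. Since $d_j=t^{-j}x+O(1/t)$, all but $s$ of the singular values of $d_j$ are $O(1/t)$. Thus $H(d_j)\ll X^2t^{-r'}$, and Lemma 9(a) gives $t^{r'}\ll\kappa X^2\ll N^{18\delta}$. By Lemma 9(c) the order of $a(d_j)$ is
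\begin{displaymath}
 \ll\kappa X^2\,h^s\,(h/t)^{r'}\ll N^{18\delta}N^{129\delta}t^{5r'}\ll N^{237\delta},
\end{displaymath}
as claimed.

There are $O(N^{237\delta+\eps})$ residues of such order. Put $\fA_j=\fA+t\fA+\ldots+t^j\fA$ and consider the map $\fA_{j-1}\times\fA\to\fA_j$ given by $(\beta,\alpha)\mapsto\beta+t^j\alpha$. In a fibre $\alpha$ determines $\beta$, and by the claim any two values of $\alpha$ differ by one of these residues. Using this for $j=1,2,3$, and $\#\fA_3\leq N$, we obtain $(\#\fA)^4\ll N^{1+711\delta+\eps}$.\\

\begin{lemma}
Each fibre of $a$ on $\cG(X)$ has $O(1+N^\eps X^{n+1}h^{-n/2})$ elements.
\end{lemma}

\textbf{Proof.} A lattice of rank $r$ is contained with index at most $Y$ in $O(Y^r)$ lattices. In this proof $M$ and $M'$ denote lattices that contain $\Lambda$ with index at most $X$.

To $\gamma$ in the given fibre we attach $M=\Lambda+\gamma\Lambda$. Let $\mathcal M$ be the set of lattices obtained in this way. If $\gamma,\gamma'$ lie in the fibre and give $M,M'$, then $\gamma-\gamma'$ maps $\Lambda'$ into $M+M'$. At primes dividing $N$ this holds because $a(\gamma-\gamma')=0$, and at the other primes $\Lambda'$ and $\Lambda$ agree. A reduced basis of $\Lambda'$ consists of vectors of length $O(1/m_1)$. So $\gamma-\gamma'$ is determined by $n$ vectors of $M+M'$ of length at most $\rho$, for some $\rho\asymp1/m_1$. Note that $\rho/l_1\asymp1/h$.

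Call a vector short if it has length at most $\rho$, and let $k(M)$ be the number of short vectors of $M$. The size of the fibre is at most
\begin{equation}\label{fibre}
 \#\mathcal M+\sum_{k(M)>1}k(M)^n .
\end{equation}

To bound the sum, let $E$ be the span of the short vectors of $M$, and $r=\dim E\geq1$. We restrict to dyadic ranges $[E\cap M:E\cap\Lambda]\asymp D$ and $\covol(E\cap\Lambda)\asymp v$. Then $k(M)\asymp\rho^rD/v$. In particular $1\ll v/l_1^r\ll X$, so there are $O(N^\eps)$ ranges. Counting reduced bases of $E\cap\Lambda$, as in \cite{Sch}, we find $O(N^\eps(v/l_1^r)^n)$ choices for $E$. There are then $O(D^r)$ choices for $E\cap M$, and $O((X/D)^n)$ choices for $M$. So each range contributes
\begin{displaymath}
 \ll N^\eps\Bigl(\frac v{l_1^r}\Bigr)^nD^r\Bigl(\frac XD\Bigr)^n\Bigl(\frac{\rho^rD}v\Bigr)^n
 \ll N^\eps X^n\Bigl(\frac D{h^n}\Bigr)^r\ll N^\eps\frac{X^{n+1}}{h^n},
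\end{displaymath}
since $D\ll X\leq h^n$.

It remains to bound $\#\mathcal M$. For distinct $M,M'\in\mathcal M$ the lattice $M+M'$ contains a non-zero short vector $w$. The number of non-zero short $w\in\Q\Lambda$ of exact order $e$ modulo $\Lambda$ is $O((e\rho/l_1)^n)=O(e^nh^{-n})$. The group $\GL(\Lambda)$ permutes the set of all pairs $(M,M')$, and it acts transitively on the $\asymp e^n$ elements of order $e$ in $\Q\Lambda/\Lambda$. So for each such $w$ the number of pairs with $w\in M+M'$ is
\begin{displaymath}
 \ll e^{-n}\sum_{M,M'}\#\{\text{elements of order $e$ in }(M+M')/\Lambda\}.
\end{displaymath}
Summing over $w$ and $e$ gives
\begin{displaymath}
 \#\mathcal M\,(\#\mathcal M-1)\ll h^{-n}\sum_{M,M'}[M+M':\Lambda]\ll h^{-n}X^{2n+2}.
\end{displaymath}
Both terms in \eqref{fibre} are now bounded as required.\\

The last two lemmas will handle the case in which \eqref{small} fails. If it holds we use Lemma 8. For general $N$ this requires a count of nilpotent elements.

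\begin{lemma}
If \eqref{small} holds for $X=2L$, then $\cN_1,\cN_3\ll\kappa L^n$. If it holds for $X=4L^2$, then $\cN_2\ll\kappa L^{2n-1}$.
\end{lemma}

\textbf{Proof.} Let $S$ and $S_0$ be the real spans of $\cB(X)$ and $\cB_0(X)$, of dimensions $k$ and $k_0$. As these matrices commute, $S_0$ consists of nilpotent matrices, and $S\supseteq\R\oplus S_0$. By Lemma 1(c),
\begin{equation}\label{B0}
 \#\cB_0(X)\ll X^{k_0}.
\end{equation}
The lattice $I\cap S$ has index at most $N$ in $R\cap S$, and it has covolume $\gg h^k$ by Lemma 1(a). Adding the integers in $[0,X]$ to the elements of $\cB_0(X)$, we find
\begin{displaymath}
 X\,\#\cB_0(X)\ll\frac{X^k}{\covol(R\cap S)}\ll N\Bigl(\frac Xh\Bigr)^k .
\end{displaymath}
If $k\geq n+1$, the right side is at most $\kappa X^{n+1}/h\leq\kappa X^{n-1}$. Together with \eqref{B0} this shows that $\#\cB_0(X)\ll\kappa X^{n-2}$ unless $k=n$ and $k_0=n-1$. Outside that case the lemma follows from Lemma 8.

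So assume $S=\R\oplus S_0$ with $k_0=n-1$. The bound for $\cN_3$ follows from Lemma 8 and \eqref{B0}. Each $\gamma$ counted by $\cN_1$ or $\cN_2$ lies in $S$, so it has a single eigenvalue, which is rational. Its determinant is $\pm p/q$ or $\pm1$. Hence the eigenvalue is $\pm1$, and $p=q$ in the case of $\cN_1$. By \eqref{B0} we get $\cN_1\ll L^n$.

For $\cN_2$ we first show that $S_0$ contains a matrix of rank at least $2$. Let $x_1,\ldots,x_{n-1}$ be a reduced basis of $R\cap S_0$, so that $1\ll\|x_i\|\ll X$. If all elements of $S_0$ had rank at most $1$, then the non-zero ones would have a common image or a common kernel. By Lemma 9(c), $I\cap S_0$ would have index $O(\kappa Xh)$ in $R\cap S_0$. Comparing covolumes would give $h^{n-1}\ll\kappa X^nh$, and with \eqref{small}
\begin{displaymath}
 h^{(n-2)/2}\ll\kappa X^2\ll N^{18\delta}.
\end{displaymath}
This is impossible, as $h^{(n-2)/2}\geq h^{n/6}\geq N^{(1-2\delta)/6}$.

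Hence, in a reduced basis of $\Lambda'$, some $2\times2$ minor of $\sum y_ix_i$ is a non-zero integral quadratic form $F(y)$. Its coefficients are $O(X^2)$, so it vanishes identically modulo $O(1)$ primes of $\cP$. A matrix counted by $\cN_2$ has the form
\begin{displaymath}
 \gamma=\pm1+\frac1{pq}\sum y_ix_i,\qquad y_i\in\Z,\quad y_i\ll X .
\end{displaymath}
Since $\deg(\gamma\mp1)=pq$ is a common denominator for the minors of $\gamma\mp1$, we have $pq\mid F(y)$. This leaves $O(X^{n-1}/L)$ vectors $y$, except for $O(1)$ pairs $(p,q)$, for which there are $O(X^{n-1})$. Thus $\cN_2\ll LX^{n-1}\ll L^{2n-1}$.

\section{Proof of Theorem 2}

Let $\delta=1/900$. If $\kappa\geq N^{2\delta}$, then Lemmas 5 and 1(c) give
\begin{equation}\label{fin1}
 |\phi(z)|^2\ll N^{-2\delta+\eps}r_\phi^{-1}.
\end{equation}

Otherwise we are in the situation \eqref{par}, and we apply Lemma 7 with $L=N^{4\delta}$. The first term there is $O(1/L)$. We treat $\cN_1$ with $X=2L$, and $\cN_2$, $\cN_3$ with $X=4L^2$.

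If \eqref{small} holds for the relevant $X$, then by Lemma 12 the corresponding terms of Lemma 7 are $O(\kappa/L)=O(N^{-2\delta})$. Here we use $n\geq3$ for the term with $\cN_3$.

If \eqref{small} fails, then $X^n\gg h^{n/2}\geq N^{1/2-\delta}$. Lemmas 10 and 11 give
\begin{displaymath}
 \#\cG(X)\ll N^{1/4+178\delta+\eps}X^{n+1}h^{-n/2}\ll N^{-1/4+179\delta+\eps}X^{n+1}.
\end{displaymath}
We have $\cN_1\leq\#\cG(2L)$ and $\cN_3\leq\cN_2\leq\#\cG(4L^2)$. So the corresponding terms of Lemma 7 are
\begin{displaymath}
 \ll N^{-1/4+179\delta+\eps}L^4=N^{-30\delta+\eps}.
\end{displaymath}

In all cases with $\kappa\leq N^{2\delta}$ we have therefore shown
\begin{equation}\label{fin2}
 |\phi(z)|^2\ll N^{-2\delta+\eps}.
\end{equation}
The first assertion of Theorem 2 follows from \eqref{fin1}, \eqref{fin2} and \eqref{li}. If ${\rm diag}(1,\ldots,1,N)^{-1}z$ also lies above $\Omega$, then the minima of $\Lambda$ are comparable as well. In that case $\kappa\ll1$, and \eqref{fin2} gives the second assertion.

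\end{document}
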